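\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}

\begin{document}

\title{Property (T) without Kazhdan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an ergodic p.m.p. equivalence relation with infinite classes and property (T) inside which every action of a countable Kazhdan group has finite orbits. The same is true of all its amplifications, and the actions are not assumed to be free or ergodic. We also show that there are II$_1$ factors with property (T) which are not generated by any projective representation of a Kazhdan group, and that every separable tracial von Neumann algebra embeds into such a factor.
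\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Kazhdan's property (T) \cite{Ka67} was extended to measured equivalence relations by Zimmer \cite{Zi81} and to II$_1$ factors by Connes and Jones \cite{CJ85}. In both settings, the basic way of obtaining it is to start from a {\it Kazhdan group}, by which we mean a countable discrete group with property (T). The orbit equivalence relation of an ergodic probability measure preserving (p.m.p.) action of a Kazhdan group has property (T), whether or not the action is free. Likewise, a II$_1$ factor has property (T) as soon as it is generated by a representation of a Kazhdan group.

Allowing non-free actions and non-regular representations makes this supply of examples very large. For instance, Chifan, Drimbe and Ioana \cite{CDI22} showed that every separable tracial von Neumann algebra is contained in a II$_1$ factor generated by a representation of a Kazhdan group. It is therefore natural to ask if property (T) always has such an origin:

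\begin{enumerate}
\item[(Q1)] Does every ergodic p.m.p. equivalence relation with infinite classes and property (T) contain, possibly after amplification, an action of a Kazhdan group whose orbits are not almost all finite?
\item[(Q2)] Is every II$_1$ factor with property (T) generated by a representation of a Kazhdan group?
\end{enumerate}

The first question is an analogue of von Neumann's problem, with property (T) in place of non-amenability and Kazhdan groups in place of free groups. The second asks for a converse to the criterion of Connes and Jones. To our knowledge, neither has been answered before. We answer both in the negative.

\begin{main}\label{A}
There is a countable ergodic p.m.p. equivalence relation $\cR$ with infinite classes such that the following hold:
\begin{enumerate}
\item $\cR$ has property (T).
\item For every $t>0$, every Kazhdan group $\Lambda$ and every homomorphism $\Lambda\rightarrow[\cR^t]$, almost every $\Lambda$-orbit is finite.
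\end{enumerate}
\end{main}

Here $\cR^t$ is the {\it amplification} of $\cR$ by $t$ and $[\cR^t]$ is its {\it full group} (see Subsection \ref{ER}).

Earlier work concerns groups which generate the whole equivalence relation. Furman \cite{Fu99} found the first ergodic p.m.p. equivalence relations which are not generated by a free action of any group. Mellick \cite{Me21} obtained such examples from Poisson processes on locally compact groups with property (T); see also \cite{GJM25}. The result closest to Theorem \ref{A} is due to Popa and Vaes \cite{PV08}, who constructed an equivalence relation with property (T) and fundamental group $\mathbb R_+^*$. By a countability argument going back to \cite{Co80,GG88}, their relation cannot be generated by a Kazhdan group, freely or not. That argument needs the action to be ergodic and does not address (Q1). Indeed, the product of the orbit relation of a Kazhdan group with the ergodic hyperfinite relation also has fundamental group $\mathbb R_+^*$. Theorem \ref{A} excludes all actions with infinite orbits, including those which have a diffuse ergodic decomposition.

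The relation in Theorem \ref{A} is explicit: put independent random labels on the vertices of the Bruhat--Tits building of $\text{PGL}_3(\mathbb Q_p)$ and move the root. More generally, let $V$ be a countably infinite set and $G<\text{Sym}(V)$ be a closed transitive subgroup. We say that $G$ has {\it growing subdegrees} if the stabilizer $K$ of a point has finite orbits and
\begin{equation}\label{growth}
\text{the set $B_D=\{v\in V\mid |Kv|\leq D\}$ is finite, for every $D\geq 1$.}
\end{equation}
Such a group is locally compact. If it is unimodular, then the Bernoulli shift $G\curvearrowright\mathbb R^V$ gives rise to a countable ergodic p.m.p. equivalence relation $\cR_G$ on $K\backslash\mathbb R^V$ (see Section \ref{Bernoulli}). We deduce Theorem \ref{A} from the following result, which also covers relative property (T).

\begin{main}\label{B}
Let $G<\emph{Sym}(V)$ be a closed transitive unimodular subgroup with growing subdegrees. Let $\Lambda_0<\Lambda$ be countable groups such that the pair $(\Lambda,\Lambda_0)$ has relative property (T). Then for every $t>0$ and every homomorphism $\Lambda\rightarrow[\cR_G^t]$, almost every $\Lambda_0$-orbit is finite.
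\end{main}

\begin{remark}
Condition \eqref{growth} cannot be dropped. If $G$ is an infinite Kazhdan group acting on $V=G$ by translations, then $K$ is trivial and $\cR_G$ is generated by a free action of $G$.
\end{remark}

\begin{remark}
In probabilistic language, Theorem \ref{B} says that an action of a Kazhdan group on $V$ which is a $G$-equivariant factor of i.i.d. labels has finite orbits almost surely. This happens even when $G$ contains Kazhdan groups acting on $V$ with finitely many orbits, as the cocompact lattices of $\text{PGL}_3(\mathbb Q_p)$ do.
\end{remark}

We now turn to (Q2). Since II$_1$ factors with property (T) have countable fundamental group \cite{Co80,Po86}, the example of Popa and Vaes has no counterpart in this setting. Nevertheless, we have:

\begin{main}\label{C}
Let $M$ be a separable II$_1$ factor. Then there is a countable set $C\subset(0,\infty)$ such that $\pi(\Lambda)'\cap M^t$ is infinite dimensional, for every $t\notin C$, every Kazhdan group $\Lambda$ and every projective representation $\pi:\Lambda\rightarrow\cU(M^t)$.

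In particular, if $M$ has property (T) and $t\notin C$, then $M^t$ is a II$_1$ factor with property (T) which is not generated by a projective representation of a Kazhdan group.
\end{main}

For example, this applies to all but countably many corners of $\text{L}(\text{SL}_3(\mathbb Z))$. Together with \cite{CDI22}, it shows that the counterexamples to (Q2) can be arbitrarily large:

\begin{mcor}\label{D}
Every separable tracial von Neumann algebra embeds into a II$_1$ factor which has property (T), has trivial outer automorphism and fundamental groups, and is not generated by a projective representation of a Kazhdan group.
\end{mcor}

\begin{remark}
Our answer for II$_1$ factors is weaker than the one for equivalence relations, because it is not stable under amplification. We do not know if there is a II$_1$ factor with property (T) none of whose amplifications is generated by a representation of a Kazhdan group.
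\end{remark}

\subsection*{Comments on the proofs}
An action of $\Lambda$ inside $\cR_G$ is a rule which, given the labels $\omega$, sends the root $o\in V$ to a point $\lambda_\omega o$, for every $\lambda\in\Lambda$. We take the labels to be Gaussian and combine three facts:
\begin{enumerate}
\item[(a)] A small noise applied to $\omega$ is unlikely to change $\lambda_\omega o$, uniformly in $\lambda\in\Lambda_0$.
\item[(b)] An event of very small probability is unlikely to survive a fixed amount of noise.
\item[(c)] By symmetry, the event $\lambda_\omega o=v$ has probability at most $1/|Kv|$.
\end{enumerate}
Fact (a) plays the deformation of a Bernoulli shift against relative property (T), an idea due to Popa \cite{Po03}. Fact (b) is a standard consequence of Nelson's hypercontractive inequality \cite{Ne73}. It takes the place of the malleability and intertwining arguments of \cite{Po03}. Fact (c) has no analogue for discrete groups. Together, these facts force $\lambda_\omega o$ to stay near the root with high probability, uniformly in $\lambda\in\Lambda_0$.

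The proof of Theorem \ref{C} is a short separability argument of the kind used in \cite{Co80,Po86,Oz02,NPS07}. The idea of combining such an argument with Shalom's finite presentation theorem comes from \cite[Section 4]{Po06}.

\section{Preliminaries}

\subsection{Property (T) for groups}\label{groups}
We refer to \cite{BHV08} for property (T). A Kazhdan group $\Lambda$ is finitely generated, has finite abelianization, and all its quotients are Kazhdan. It admits a {\it Kazhdan pair} $(S,\kappa)$. This means that $S\subset\Lambda$ is finite, $\kappa>0$, and a unitary representation $\sigma$ of $\Lambda$ has a nonzero invariant vector whenever it has a vector $\xi$ with $\max_{g\in S}\|\sigma(g)\xi-\xi\|<\kappa\|\xi\|$. We will also use the following three results.

\begin{theorem}\label{known}
Let $\Lambda$ be a countable group.
\begin{enumerate}
\item If $\Lambda_0<\Lambda$ and $(\Lambda,\Lambda_0)$ has relative property (T), then every sequence of normalized positive definite functions on $\Lambda$ which converges to $1$ pointwise converges to $1$ uniformly on $\Lambda_0$.
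\item If $\Lambda$ is Kazhdan, then it is a quotient of a finitely presented Kazhdan group.
\item If $\Lambda$ has finite abelianization and $\Lambda/Z$ is Kazhdan, for a central subgroup $Z$, then $\Lambda$ is Kazhdan.
\end{enumerate}
\end{theorem}

Part (1) is due to Jolissaint \cite{Jo05}, part (2) to Shalom \cite{Sh00} and part (3) to Serre (see \cite[Theorem 1.7.11]{BHV08}).

\subsection{Equivalence relations}\label{ER}
Let $\cS$ be a countable Borel equivalence relation on a standard finite measure space $(Z,m)$. For a Borel set $E\subset\cS$, put $\widetilde m(E)=\int_Z|\{z'\mid(z,z')\in E\}|\,\text{d}m(z)$. We say that $\cS$ is {\it measure preserving} if $\widetilde m$ is invariant under the flip $(z,z')\mapsto(z',z)$. The {\it full group} $[\cS]$ consists of the Borel automorphisms of $Z$ whose graph is contained in $\cS$, identified when they agree almost everywhere. If $\Lambda$ is countable, then every homomorphism $\Lambda\rightarrow[\cS]$ is represented by a Borel action which preserves each $\cS$-class. To see this, choose representatives and replace them by the identity on a suitable $\cS$-invariant null set.

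Let $\cR$ be a countable ergodic p.m.p. equivalence relation with infinite classes on $(X,\mu)$. Write $[n]=\{1,\dots,n\}$. We endow $X\times[n]$ with the product of $\mu$ and the counting measure, and let $\cR^n$ be the relation in which $(x,i)$ and $(y,j)$ are equivalent if $(x,y)\in\cR$. For $0<t\leq n$, the {\it amplification} $\cR^t$ is the restriction of $\cR^n$ to a Borel set of measure $t$. Extending automorphisms by the identity, we view $[\cR^t]$ as a subgroup of $[\cR^n]$.

A {\it representation} of $\cR$ on a separable Hilbert space $\cH$ is a Borel map $c:\cR\rightarrow\cU(\cH)$ such that $c(x,y)c(y,z)=c(x,z)$. The relation $\cR$ has {\it property (T)} \cite{Zi81} if the following holds for every representation $c$. Suppose that there are Borel maps $\xi_k$ from $X$ to the unit sphere of $\cH$ such that $\|c(x,y)\xi_k(y)-\xi_k(x)\|\rightarrow 0$, for almost every $(x,y)\in\cR$. Then there is a Borel map $\xi$ from $X$ to the unit sphere of $\cH$ such that $c(x,y)\xi(y)=\xi(x)$, for almost every $(x,y)\in\cR$.

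We will recognize finite orbits by means of the following standard criterion.

\begin{lemma}\label{finite}
Let $\cS$ be a countable measure preserving equivalence relation on a standard finite measure space $(Z,m)$ and $\Lambda_0\rightarrow[\cS]$ be a homomorphism, where $\Lambda_0$ is countable. Assume that for every $\varepsilon>0$ there is a Borel set $E\subset\cS$ with $\widetilde m(E)<\infty$ such that
$$\text{$m(\{z\in Z\mid(z,\lambda z)\notin E\})\leq\varepsilon$, for every $\lambda\in\Lambda_0$.}$$
Then almost every $\Lambda_0$-orbit is finite.
\end{lemma}

{\it Proof.}
The action $\lambda\cdot(z,z')=(z,\lambda z')$ preserves $\widetilde m$, so it gives a unitary representation of $\Lambda_0$ on $\text{L}^2(\cS,\widetilde m)$. Let $Z_\infty$ be the set of points with infinite orbit and $\xi$ be the characteristic function of $\{(z,z)\mid z\in Z_\infty\}$. Let $\eta$ be the vector of minimal norm in the closed convex hull of $\{\lambda\cdot\xi\mid\lambda\in\Lambda_0\}$. Then $\eta$ is invariant and is supported on the pairs $(z,z')$ with $z\in Z_\infty$ and $z'\in\Lambda_0z$. For almost every $z\in Z_\infty$, the function $\eta(z,\cdot)$ is square summable and constant on the infinite set $\Lambda_0z$. Hence $\eta=0$.

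Given $\varepsilon>0$, let $E$ be as in the hypothesis. Then $\langle\lambda\cdot\xi,1_E\rangle\geq m(Z_\infty)-\varepsilon$, for every $\lambda\in\Lambda_0$. Thus, $0=\langle\eta,1_E\rangle\geq m(Z_\infty)-\varepsilon$. As $\varepsilon$ is arbitrary, $m(Z_\infty)=0$.
\hfill$\blacksquare$

\subsection{Gaussian noise}\label{noise}
Let $V$ be a countable set and $\bP$ be the product of standard Gaussian measures on $\mathbb R^V$. For $\rho\in(0,1)$, we denote by $\bP_\rho$ the law of the pair
$$(\omega,\omega')=(\omega,\rho\,\omega+\sqrt{1-\rho^2}\,\zeta),$$
where $\omega$ and $\zeta$ are independent and have law $\bP$. Both marginals of $\bP_\rho$ are equal to $\bP$, and $\bP_\rho$ is invariant under the diagonal action of $\text{Sym}(V)$.

The Ornstein--Uhlenbeck operators $(T_\rho f)(\omega)=\int f(\rho\,\omega+\sqrt{1-\rho^2}\,\zeta)\,\text{d}\bP(\zeta)$ are self-adjoint on $\text{L}^2(\bP)$, satisfy $T_\rho T_{\rho'}=T_{\rho\rho'}$, and converge strongly to the identity as $\rho\rightarrow 1$. Nelson's inequality \cite{Ne73} (see also \cite[Chapter 5]{Ja97}) states that $\|T_rf\|_2\leq\|f\|_{1+r^2}$, for every $r\in(0,1)$. For a Borel set $A\subset\mathbb R^V$ we have $\bP_\rho(A\times A)=\langle T_\rho1_A,1_A\rangle=\|T_{\sqrt\rho}1_A\|_2^2$. This gives:

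\begin{lemma}\label{hyper}
Let $A\subset\mathbb R^V$ be a Borel set.
\begin{enumerate}
\item $\lim_{\rho\rightarrow 1}\bP_\rho(A\times A)=\bP(A)$.
\item $\bP_\rho(A\times A)\leq\bP(A)^{1+\gamma}$, for every $\rho\in(0,1)$, where $\gamma=\frac{1-\rho}{1+\rho}>0$.
\end{enumerate}
\end{lemma}

\section{Bernoulli equivalence relations of permutation groups}\label{Bernoulli}

In this section we define $\cR_G$ and record its basic properties. These are known for cross section equivalence relations in general (see, e.g., \cite{Me21}), but the proofs are short in our case and we include them.

\begin{notation}\label{setup}
Let $V$ be a countably infinite set and $o\in V$. Let $G<\text{Sym}(V)$ be a closed transitive subgroup such that the stabilizer $K$ of $o$ has finite orbits. Then $K$ is compact and open, and $G$ is locally compact, second countable and not compact. We assume that $G$ is unimodular. We denote by
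\begin{enumerate}
\item $\Omega\subset\mathbb R^V$ the $\bP$-conull Borel set of injective maps $\omega:V\rightarrow\mathbb R$.
\item $G\curvearrowright(\Omega,\bP)$ the p.m.p. action given by $(g\omega)(v)=\omega(g^{-1}v)$. It is free, since the elements of $\Omega$ are injective.
\item $X=K\backslash\Omega$ the quotient space and $\mu$ the image of $\bP$ on $X$. Since $K$ is compact, $X$ is a standard Borel space and the quotient map has a Borel section.
\item $[\omega,v]=Kg^{-1}\omega\in X$, for $\omega\in\Omega$ and $v=go\in V$. This does not depend on the choice of $g$, and $[h\omega,hv]=[\omega,v]$, for every $h\in G$.
\item $W=V\times[n]$ and $W_o=\{o\}\times[n]$, whenever an integer $n\geq 1$ has been fixed. We let $G$ act on the first coordinate of $W$, and put $[\omega,w]=([\omega,v],i)\in X\times[n]$, for $w=(v,i)\in W$.
\end{enumerate}
\end{notation}

\begin{definition}
The {\it Bernoulli equivalence relation} of $G$ is the relation on $(X,\mu)$ given by
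$$\cR_G=\{([\omega,u],[\omega,v])\mid\omega\in\Omega,\;u,v\in V\}.$$
\end{definition}

Thus, $K\omega$ and $K\omega'$ are equivalent exactly when $G\omega=G\omega'$. If $s:X\rightarrow\Omega$ is a Borel section, then $\cR_G$ is the union of the graphs of the maps $x\mapsto[s(x),v]$, $v\in V$. So $\cR_G$ is a countable Borel equivalence relation. By freeness, $Kg^{-1}\omega=Kh^{-1}\omega$ forces $gK=hK$. Therefore,
\begin{equation}\label{class}
\text{for every $\omega\in\Omega$, the map $v\mapsto[\omega,v]$ is a bijection from $V$ onto an $\cR_G$-class.}
\end{equation}

The next lemma is the mass transport principle of \cite{BLPS99}. We write $\bE$ for expectation.

\begin{lemma}\label{MTP}
Let $G\curvearrowright Y$ be a Borel p.m.p. action and $n\geq 1$.
\begin{enumerate}
\item If $F:Y\times W\times W\rightarrow[0,\infty]$ is Borel and $G$-invariant, then
$$\sum_{w\in W_o}\sum_{w'\in W}\bE\,F(y,w,w')=\sum_{w\in W_o}\sum_{w'\in W}\bE\,F(y,w',w).$$
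\item Let $(\theta_y)_{y\in Y}$ be a Borel family of permutations of $W$ such that $\theta_{gy}(gw)=g\theta_y(w)$, for all $g\in G$, $y\in Y$ and $w\in W$. If $f:Y\times W\rightarrow[0,\infty]$ is Borel and $G$-invariant, then
$$\sum_{w\in W_o}\bE\,f(y,\theta_yw)=\sum_{w\in W_o}\bE\,f(y,w).$$
\end{enumerate}
\end{lemma}

{\it Proof.}
(1) The function $a(u,v)=\sum_{i,j\in[n]}\bE\,F(y,(u,i),(v,j))$ on $V\times V$ is $G$-invariant. Normalize the Haar measure of $G$ so that $K$ has measure $1$. As $G$ is unimodular,
$$\sum_{v\in V}a(o,v)=\int_Ga(o,go)\,\text{d}g=\int_Ga(g^{-1}o,o)\,\text{d}g=\int_Ga(go,o)\,\text{d}g=\sum_{v\in V}a(v,o).$$

(2) Apply (1) to $F(y,w,w')=1_{\{\theta_yw=w'\}}f(y,w')$.
\hfill$\blacksquare$

\begin{proposition}\label{basic}
$\cR_G$ is p.m.p., is ergodic and has infinite classes. If $G$ has property (T), then so does $\cR_G$.
\end{proposition}

{\it Proof.}
The classes are infinite by \eqref{class}. Given a Borel set $E\subset\cR_G$, apply Lemma \ref{MTP}(1) with $n=1$ to $F(\omega,u,v)=1_E([\omega,u],[\omega,v])$. By \eqref{class}, this says that $E$ and its flip have the same $\widetilde\mu$-measure. Hence $\cR_G$ is p.m.p.

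If $B\subset V$ is finite, then $\{g\in G\mid gB\cap B\neq\emptyset\}$ is compact, so there is $g\in G$ with $gB\cap B=\emptyset$. Approximating by cylinder sets, it follows that $\bP(A)=\bP(A)^2$, for every $G$-invariant Borel set $A\subset\Omega$. Since the preimage in $\Omega$ of an $\cR_G$-invariant set is $G$-invariant, $\cR_G$ is ergodic.

Assume that $G$ has property (T). Let $c:\cR_G\rightarrow\cU(\cH)$ and $(\xi_k)$ be as in Subsection \ref{ER}. For $g\in G$ and $\eta\in\text{L}^2(\Omega,\cH)$, define
$$(\sigma(g)\eta)(\omega)=c([\omega,o],[\omega,go])\,\eta(g^{-1}\omega).$$
Since $[g^{-1}\omega,v]=[\omega,gv]$, the cocycle identity shows that $\sigma$ is a unitary representation. It is continuous, because on the open subgroup $K$ it is a multiple of the Koopman representation.

The unit vectors $\eta_k(\omega)=\xi_k([\omega,o])$ are $K$-invariant. By dominated convergence, $\|\sigma(g)\eta_k-\eta_k\|\rightarrow 0$, for every $g\in G$. The convergence is uniform on compact sets, as these meet only finitely many cosets $gK$. Thus, $\sigma$ has a nonzero invariant vector $\eta$. Being $K$-invariant, $\eta$ has the form $\eta(\omega)=\xi([\omega,o])$, for a Borel map $\xi:X\rightarrow\cH$. Invariance under a set of representatives for $G/K$ gives $c(x,y)\xi(y)=\xi(x)$, for almost every $(x,y)\in\cR_G$. By ergodicity, $\|\xi(x)\|$ is almost everywhere equal to a nonzero constant. Dividing by this constant finishes the proof.
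\hfill$\blacksquare$

\section{Kazhdan groups inside Bernoulli equivalence relations}

This section contains the proofs of Theorems \ref{A} and \ref{B}. We keep Notation \ref{setup}.

Fix $n\geq 1$, a countable group $\Lambda$ and a Borel action of $\Lambda$ on $X\times[n]$ which preserves each $\cR_G^n$-class. By \eqref{class}, for every $\omega\in\Omega$ and $\lambda\in\Lambda$ there is a unique permutation $\lambda_\omega$ of $W$ such that
$$\text{$[\omega,\lambda_\omega w]=\lambda[\omega,w]$, for every $w\in W$.}$$
The map $\lambda\mapsto\lambda_\omega$ is a homomorphism and depends on $\omega$ in a Borel way. Since $[g\omega,gw]=[\omega,w]$, we also have
\begin{equation}\label{equiv}
\text{$\lambda_{g\omega}(gw)=g(\lambda_\omega w)$, for every $g\in G$, $\omega\in\Omega$ and $w\in W$.}
\end{equation}

For $\lambda\in\Lambda$, $w\in W_o$ and $w'\in W$, let $A(\lambda,w,w')=\{\omega\in\Omega\mid\lambda_\omega w=w'\}$. As $w'$ varies, these sets form a Borel partition of $\Omega$. For $\rho\in(0,1)$, we define $\varphi_\rho:\Lambda\rightarrow[0,1]$ by
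\begin{equation}\label{phi}
\varphi_\rho(\lambda)=\frac1n\sum_{w\in W_o}\bP_\rho(\lambda_\omega w=\lambda_{\omega'}w)=\frac1n\sum_{w\in W_o}\sum_{w'\in W}\bP_\rho\big(A(\lambda,w,w')\times A(\lambda,w,w')\big).
\end{equation}

\begin{lemma}\label{pd}
The function $\varphi_\rho$ is positive definite and $\varphi_\rho(e)=1$. Moreover, $\lim_{\rho\rightarrow 1}\varphi_\rho(\lambda)=1$, for every $\lambda\in\Lambda$.
\end{lemma}

{\it Proof.}
For $y=(\omega,\omega')\in\Omega\times\Omega$ and $\lambda\in\Lambda$, consider the permutation $d_y(\lambda)=\lambda_{\omega'}\lambda_\omega^{-1}$ of $W$. If $\lambda,\nu\in\Lambda$ and $w\in W$, then
\begin{align*}
d_y(\lambda)(\lambda_\omega w)=d_y(\nu)(\lambda_\omega w)&\iff\lambda_{\omega'}w=\nu_{\omega'}\nu_\omega^{-1}\lambda_\omega w\\
&\iff(\nu^{-1}\lambda)_{\omega'}w=(\nu^{-1}\lambda)_\omega w.
\end{align*}
By \eqref{equiv}, we may apply Lemma \ref{MTP}(2) to $Y=(\Omega\times\Omega,\bP_\rho)$, $\theta_y=\lambda_\omega$ and $f(y,w)=1_{\{d_y(\lambda)w=d_y(\nu)w\}}$. This gives
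$$\varphi_\rho(\nu^{-1}\lambda)=\frac1n\sum_{w\in W_o}\int_{\Omega\times\Omega}\big\langle\delta_{d_y(\lambda)w},\delta_{d_y(\nu)w}\big\rangle_{\ell^2(W)}\,\text{d}\bP_\rho(y).$$
The right side is a positive definite kernel in $(\lambda,\nu)$. Hence $\varphi_\rho$ is positive definite, and clearly $\varphi_\rho(e)=1$.

Each term of the double sum in \eqref{phi} is at most $\bP(A(\lambda,w,w'))$, and converges to this number as $\rho\rightarrow 1$ by Lemma \ref{hyper}(1). Since $\sum_{w'}\bP(A(\lambda,w,w'))=1$, dominated convergence gives the moreover assertion.
\hfill$\blacksquare$

The following estimate is the key point. It says that an element which is stable under noise rarely moves the root to a point with a large $K$-orbit. Recall that $B_D=\{v\in V\mid|Kv|\leq D\}$.

\begin{lemma}\label{tight}
Let $\rho\in(0,1)$ and $\gamma=\frac{1-\rho}{1+\rho}$. Then for every $\lambda\in\Lambda$ and $D\geq 1$ we have
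$$\frac1n\sum_{w\in W_o}\bP\big(\lambda_\omega w\notin B_D\times[n]\big)\leq 1-\varphi_\rho(\lambda)+D^{-\gamma}.$$
\end{lemma}

{\it Proof.}
Fix $w\in W_o$ and write $A(w')=A(\lambda,w,w')$. Since $K$ fixes $w$, equation \eqref{equiv} gives $kA(w')=A(kw')$, for every $k\in K$ and $w'\in W$. Thus, if $w'=(v,j)$, then the sets $A(w'')$ with $w''\in Kw'$ are $|Kv|$ pairwise disjoint sets of equal probability. Hence
\begin{equation}\label{symm}
\text{$\bP(A(w'))\leq\frac{1}{|Kv|}\leq\frac1D$, for every $w'=(v,j)\notin B_D\times[n]$.}
\end{equation}
By Lemma \ref{hyper}(2) and \eqref{symm}, we get
\begin{align*}
\bP_\rho\big(\lambda_\omega w=\lambda_{\omega'}w\notin B_D\times[n]\big)&=\sum_{w'\notin B_D\times[n]}\bP_\rho(A(w')\times A(w'))\\
&\leq\sum_{w'\notin B_D\times[n]}\bP(A(w'))^{1+\gamma}\leq D^{-\gamma}\sum_{w'\in W}\bP(A(w'))=D^{-\gamma}.
\end{align*}
Since the first marginal of $\bP_\rho$ is $\bP$, it follows that
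$$\bP\big(\lambda_\omega w\notin B_D\times[n]\big)\leq\bP_\rho(\lambda_\omega w\neq\lambda_{\omega'}w)+D^{-\gamma}.$$
Averaging over $w\in W_o$ gives the conclusion.
\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{B}}
Since $[\cR_G^t]\subset[\cR_G^n]$ for $n\geq t$, we may assume that $t=n$ is an integer, so that we are in the above setting. Let $m$ be the product of $\mu$ and the counting measure on $X\times[n]$. We verify the hypothesis of Lemma \ref{finite}.

Let $\varepsilon>0$. By Lemma \ref{pd} and Theorem \ref{known}(1), there is $\rho\in(0,1)$ such that $1-\varphi_\rho(\lambda)\leq\varepsilon/2n$, for every $\lambda\in\Lambda_0$. Having fixed $\rho$, and thus $\gamma>0$, choose $D\geq 1$ such that $D^{-\gamma}\leq\varepsilon/2n$. Lemma \ref{tight} gives
\begin{equation}\label{uniform}
\text{$\sum_{w\in W_o}\bP\big(\lambda_\omega w\notin B_D\times[n]\big)\leq\varepsilon$, for every $\lambda\in\Lambda_0$.}
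\end{equation}
Define
$$E=\{([\omega,w],[\omega,w'])\mid\omega\in\Omega,\;w\in W_o,\;w'\in B_D\times[n]\}\subset\cR_G^n.$$
Every $z\in X\times[n]$ can be written as $z=[\omega,w]$ with $w\in W_o$, and $\omega$ is unique up to the action of $K$. Since $B_D$ is $K$-invariant, for any such $\omega$ we have
$$\{z'\mid(z,z')\in E\}=\{[\omega,w']\mid w'\in B_D\times[n]\}.$$
Using a Borel section $X\rightarrow\Omega$, we see that $E$ is Borel. By \eqref{class} and \eqref{growth}, $\widetilde m(E)=n^2|B_D|<\infty$. Moreover, $(z,\lambda z)\in E$ if and only if $\lambda_\omega w\in B_D\times[n]$. Therefore, \eqref{uniform} says that
$$\text{$m(\{z\in X\times[n]\mid(z,\lambda z)\notin E\})\leq\varepsilon$, for every $\lambda\in\Lambda_0$.}$$
By Lemma \ref{finite}, almost every $\Lambda_0$-orbit is finite.
\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{A}}
Let $p$ be a prime, $G=\text{PGL}_3(\mathbb Q_p)$ and $V$ be the set of homothety classes of $\mathbb Z_p$-lattices in $\mathbb Q_p^3$. Then $V$ is countably infinite and $G$ acts transitively on it. The stabilizer of the class $o$ of $\mathbb Z_p^3$ is the compact open subgroup $K=\text{PGL}_3(\mathbb Z_p)$.

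The action is faithful. Indeed, suppose that $g\in\text{GL}_3(\mathbb Q_p)$ fixes every class. After multiplying $g$ by a scalar, we have $g\mathbb Z_p^3=\mathbb Z_p^3$. Then $g$ preserves volume, so $gL=L$, for every lattice $L$. For $x\in\mathbb Q_p^3$, the module $\mathbb Z_px$ is the intersection of the lattices $\mathbb Z_px+p^k\mathbb Z_p^3$, $k\geq 1$. So $g$ preserves every line and is a scalar. Since $K$ is compact and open, it follows that $G$ is a closed subgroup of $\text{Sym}(V)$.

The group $\text{SL}_3(\mathbb Q_p)$ has property (T) \cite[Theorem 1.4.15]{BHV08} and its image in $G$ is a closed subgroup of finite index. Hence $G$ has property (T). In particular, it is unimodular.

It remains to check \eqref{growth}. Every class contains a unique lattice $L\subset\mathbb Z_p^3$ which is not contained in $p\mathbb Z_p^3$. By the elementary divisor theorem, $L$ lies in the $\text{GL}_3(\mathbb Z_p)$-orbit of $\mathbb Z_pe_1+p^a\mathbb Z_pe_2+p^b\mathbb Z_pe_3$, for some $0\leq a\leq b$. This orbit contains the lattices
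$$L_x=\mathbb Z_p(e_1+xe_3)+p^a\mathbb Z_pe_2+p^b\mathbb Z_pe_3,\qquad x\in\{0,1,\dots,p^b-1\}.$$
As $L_x\cap\mathbb Q_pe_3=p^b\mathbb Z_pe_3$, these lattices are distinct. They have the same volume, so their classes are distinct as well. Thus, the $K$-orbit of the class of $L$ has at least $p^b$ elements. For a given $b$, there are only finitely many lattices between $p^b\mathbb Z_p^3$ and $\mathbb Z_p^3$. Hence $B_D$ is finite, for every $D\geq 1$.

Let $\cR=\cR_G$. By Proposition \ref{basic}, $\cR$ is an ergodic p.m.p. equivalence relation with infinite classes and property (T). Part (2) follows from Theorem \ref{B} with $\Lambda_0=\Lambda$.
\hfill$\blacksquare$

\section{Kazhdan groups inside II$_1$ factors}

In this section we prove Theorem \ref{C} and Corollary \ref{D}. Recall that if $(M,\tau)$ is a II$_1$ factor and $0<t\leq n$, then $M^t=p(\mathbb M_n(\mathbb C)\otimes M)p$, where $p$ is a projection with $(\text{Tr}\otimes\tau)(p)=t$. Amplification preserves property (T) \cite{Po86} and does not change the outer automorphism or fundamental groups.

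We first observe that projective representations generate no more algebras than ordinary ones.

\begin{lemma}\label{proj}
Let $M$ be a II$_1$ factor and $\pi:\Lambda\rightarrow\cU(M)$ be a projective representation of a Kazhdan group. Then there is a Kazhdan subgroup $H<\cU(M)$ such that $\mathbb TH=\mathbb T\pi(\Lambda)$.
\end{lemma}

{\it Proof.}
Let $S$ be a finite generating set of $\Lambda$, let $\Gamma<\cU(M)$ be the group generated by $\pi(S)$, and put $Z=\Gamma\cap\mathbb T1$. Then $\Gamma/Z$ is a quotient of $\Lambda$, so it is Kazhdan and has finite abelianization. Hence the image of $Z$ in the finitely generated abelian group $\Gamma^{\text{ab}}$ has finite index. Choose $z_1,\dots,z_r\in Z$ whose images form a basis of a free abelian subgroup of finite index in $\Gamma^{\text{ab}}$. Since $\mathbb T$ is divisible, there is a character $\chi:\Gamma\rightarrow\mathbb T$ with $\chi(z_i)=z_i^{-1}$, for every $i$.

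Let $H$ be the image of the homomorphism $\Gamma\ni u\mapsto\chi(u)u$. Then $\mathbb TH=\mathbb T\Gamma=\mathbb T\pi(\Lambda)$, and so $H/(H\cap\mathbb T1)\cong\Gamma/Z$ is Kazhdan. As the homomorphism kills $z_1,\dots,z_r$, the abelianization of $H$ is finite. By Theorem \ref{known}(3), $H$ is Kazhdan.
\hfill$\blacksquare$

\begin{lemma}\label{count}
Let $M$ be a separable II$_1$ factor and $\Lambda$ be a Kazhdan group. Let $C(\Lambda)$ be the set of $t>0$ for which there is a homomorphism $\pi:\Lambda\rightarrow\cU(M^t)$ with $\pi(\Lambda)'\cap M^t=\mathbb C1$. Then $C(\Lambda)$ is countable.
\end{lemma}

{\it Proof.}
Otherwise, $I=C(\Lambda)\cap[1/n,n]$ is uncountable, for some $n\geq 1$. Let $N=\mathbb M_n(\mathbb C)\otimes M$ and let $\|\cdot\|_2$ be the norm associated with $\text{Tr}\otimes\tau$. For $t\in I$, choose a projection $p_t\in N$ of trace $t$ and a homomorphism $\pi_t:\Lambda\rightarrow\cU(p_tNp_t)$ such that $\pi_t(\Lambda)'\cap p_tNp_t=\mathbb Cp_t$.

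Let $(S,\kappa)$ be a Kazhdan pair for $\Lambda$ with $e\in S$, and choose $\delta>0$ with $\delta<\kappa(n^{-1/2}-\delta)$. Since $\text{L}^2(N)^S$ is separable, there are $s\neq t$ in $I$ such that
$$\text{$\|\pi_s(g)-\pi_t(g)\|_2<\delta$, for every $g\in S$.}$$
Consider the unitary representation of $\Lambda$ on $p_s\text{L}^2(N)p_t$ given by $\sigma(g)\xi=\pi_s(g)\xi\pi_t(g)^*$, and let $\xi=p_sp_t$. Then $\|\xi\|_2\geq\|p_t\|_2-\|p_s-p_t\|_2\geq n^{-1/2}-\delta$. Thus, for every $g\in S$,
$$\|\sigma(g)\xi-\xi\|_2=\|\pi_s(g)\xi-\xi\pi_t(g)\|_2=\|p_s(\pi_s(g)-\pi_t(g))p_t\|_2<\delta<\kappa\|\xi\|_2.$$
Hence $\sigma$ has a nonzero invariant vector $\eta$. Let $v\in p_sNp_t$ be the partial isometry in the polar decomposition of $\eta$. By uniqueness of this decomposition, $\pi_s(g)v=v\pi_t(g)$, for every $g\in\Lambda$. So $vv^*\leq p_s$ and $v^*v\leq p_t$ are nonzero projections which commute with $\pi_s(\Lambda)$ and $\pi_t(\Lambda)$, respectively. It follows that $vv^*=p_s$ and $v^*v=p_t$. Taking traces gives $s=t$, a contradiction.
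\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{C}}
Let $C_0$ be the union of the sets $C(\Lambda)$ over all finitely presented Kazhdan groups $\Lambda$. There are countably many such groups up to isomorphism, so $C_0$ is countable by Lemma \ref{count}. By Theorem \ref{known}(2), $C(H)\subset C_0$, for every Kazhdan group $H$. Let $C$ be the countable set of finite sums of elements of $C_0$.

Suppose that $\pi:\Lambda\rightarrow\cU(M^t)$ is a projective representation of a Kazhdan group and that $P=\pi(\Lambda)'\cap M^t$ is finite dimensional. By Lemma \ref{proj}, $P=H'\cap M^t$, for a Kazhdan subgroup $H<\cU(M^t)$. Let $q_1,\dots,q_k$ be minimal projections of $P$ whose sum is $1$. Then $q_iM^tq_i\cong M^{t_i}$, where $t_1+\dots+t_k=t$. The image of the homomorphism $H\ni u\mapsto uq_i\in\cU(q_iM^tq_i)$ has relative commutant $q_iPq_i=\mathbb Cq_i$. Thus, $t_i\in C(H)\subset C_0$, for every $i$, and so $t\in C$. This proves the first assertion.

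The second assertion follows, since $M^t$ has property (T) whenever $M$ does, and a set which generates $M^t$ has trivial relative commutant.
\hfill$\blacksquare$

\subsection{Proof of Corollary \ref{D}}
Let $(P,\tau)$ be a separable tracial von Neumann algebra and $R$ be the hyperfinite II$_1$ factor. By \cite[Theorem A(2)]{CDI22}, every separable tracial von Neumann algebra embeds into a separable II$_1$ factor which has property (T) and trivial outer automorphism and fundamental groups. Let $M$ be such a factor containing $P\overline\otimes R$, and let $C$ be the set given by Theorem \ref{C}.

Choose $t\in(0,1)\setminus C$ and a projection $q\in R$ of trace $t$. Then $x\mapsto x\otimes q$ is a unital embedding of $P$ into $(1\otimes q)M(1\otimes q)=M^t$ which preserves the normalized traces. The factor $M^t$ has property (T) and trivial outer automorphism and fundamental groups. By Theorem \ref{C}, it is not generated by a projective representation of a Kazhdan group.
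\hfill$\blacksquare$

\end{document}
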